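\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\NEb}{\overline{\mathrm{NE}}}

\begin{document}
\title[On the termination of flips]{On the termination of flips\\ in positive characteristic}
\author{Claude}
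\date{Autonomous unpublished manuscript}

\begin{abstract}
In positive characteristic and in every dimension, we show that each Minimal Model Program of a smooth variety of general type terminates, provided that contractions and flips exist. Termination with general scaling, and termination in dimension four, hold without this proviso.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

To construct a minimal model, one needs to know that the steps of the Minimal Model Program (MMP) exist and that they stop. This paper shows that for varieties of general type in positive characteristic, the first statement implies the second. We work over an algebraically closed field $k$ of characteristic $p>0$, with no restriction on $p$ or on the dimension.

\begin{thmA}\label{thm:main}
Assume the existence of contractions and flips in dimension $n$.

Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair of dimension $n$ which has a log resolution. Suppose that $K_X+\Delta$ is big, or that $\Delta$ is big and $K_X+\Delta$ is pseudoeffective. Then every $(K_X+\Delta)$-MMP terminates. Moreover, only finitely many birational models of $X$ occur in all these MMPs taken together.
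\end{thmA}

The assumption is spelled out in Definition \ref{dfn:step}. A log resolution is required only for the pair from which the MMP starts, so the theorem applies to every smooth projective variety of general type. We assume neither resolution of singularities nor $F$-regularity for the other varieties in the MMP, and we assume nothing in lower dimensions.

Theorem \ref{thm:main} rests on the next result, which is unconditional. As explained in \S\ref{sec:steps}, the extremal ray of any step of an MMP of $X$ can be viewed as a ray in $N_1(X)_\R$.

\begin{thmA}\label{thm:rays}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair which has a log resolution, and suppose that $\Delta$ or $K_X+\Delta$ is big.
\begin{enumerate}
\item[(i)] The steps of all $(K_X+\Delta)$-MMPs define only finitely many rays in $N_1(X)_\R$.
\item[(ii)] If $L\in N^1(X)_\R$ lies outside a certain finite union of hyperplanes, then every $(K_X+\Delta)$-MMP with scaling of $L$ terminates, after a number of steps bounded independently of $L$.
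\end{enumerate}
\end{thmA}

\begin{corA}\label{cor:models}
Assume the existence of contractions and flips in dimension $n$. Then every pair of dimension $n$ as in Theorem \ref{thm:rays} has a minimal model or a Mori fibre space.
\end{corA}

For an arbitrary MMP we prove the following, again unconditionally.

\begin{thmA}\label{thm:low}
Let $(X,\Delta)$ be as in Theorem \ref{thm:rays} and let $b>0$. There is an integer $N$ such that every $(K_X+\Delta)$-MMP has at most $N$ steps $Y\dashrightarrow Y^+$ whose exceptional locus on $Y$ contains the centre of a divisor of log discrepancy at most $b$ with respect to $(Y,\Delta_Y)$.
\end{thmA}

Thus for these pairs, pseudoeffective or not, termination follows from any upper bound on minimal log discrepancies in terms of the dimension. Shokurov's criterion \cite{Sho04} asks instead for their semicontinuity and for the ascending chain condition. An upper bound is known in codimension two, and we obtain:

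\begin{corA}\label{cor:four}
Let $(X,\Delta)$ be as in Theorem \ref{thm:rays}. Then every $(K_X+\Delta)$-MMP is eventually an isomorphism in codimension two. If $\dim X=4$, then every $(K_X+\Delta)$-MMP terminates.
\end{corA}

We outline the proofs. Since the boundary is big, the transforms of the members of a fixed ample linear system on $X$ have log canonical thresholds bounded away from zero along the MMP. Together with bend-and-break, this bounds the numerical class of a curve in each extremal ray. The main difficulty is to bound the denominators of these classes. A large denominator allows us to construct, on a torus cover of a model of $X$, a family of functions which have very high multiplicity at a smooth point and which degenerate to the equation of a divisor of small degree. To reach a contradiction we need the semicontinuity of log canonical thresholds on a singular variety. This is the technical heart of the paper, and it is proved in Section \ref{sec:lct}.

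\begin{thmA}\label{thm:lct}
Let $W$ be a normal affine variety of dimension $d$ with canonical singularities and with $\omega_W\simeq\OO_W$. Set $O=k[[\lambda]]$, and let $x\in W(O)$ be a point whose generic point $x_\eta$ lies in the smooth locus of $W$. If $\Phi\in k[W]\otimes_kO$ has multiplicity at least $\mu\geq1$ at $x_\eta$, and if its reduction $\Phi_0\in k[W]$ is non-zero, then
$$\lct(W;\Phi_0)\leq d/\mu.$$
\end{thmA}

\medskip

We now place these results among earlier work. In characteristic zero, termination with scaling for pairs with big boundary is proved in \cite{BCHM}. Lazi\'c and Tsakanikas \cite{LT} reduced the existence of minimal models of log canonical pairs to the case of smooth varieties, and pointed to the lack of an inductive approach to termination for non-pseudoeffective pairs. The existence of minimal models in characteristic zero has since been announced in \cite{OAI}, and Landi \cite{Lan} has proved the semicontinuity and boundedness of minimal log discrepancies there.

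The closest precedent is the theorem of Hashizume \cite{Has}: over $\mathbb C$, every MMP of a klt pair with $\Delta$ or $K_X+\Delta$ big terminates. It builds on the bound for Cartier indices of Han, Qi and Zhuang \cite{HQZ}, which in turn uses the estimate of Xu and Zhuang \cite{XZ} for local volumes. We take from \cite{HQZ} the idea that log canonical thresholds of linear systems control denominators. We take from \cite{Has} the idea of proving that there are finitely many rays, and then recovering each model from a minimal model by boundedly many inverse steps. The proofs in these papers depend on \cite{BCHM} and on vanishing theorems.

In positive characteristic, the MMP for threefolds with $p>5$ was developed in \cite{HX,Bir,BW}, and certain fourfold MMPs were constructed in \cite{HW23}. The argument of \cite[Theorem 5-1-15]{KMM} treats terminal fourfold flips. We do not know of an earlier termination theorem for pairs of general type which holds in all dimensions.

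For smooth $W$, Theorem \ref{thm:lct} is known; see \cite{Zhu}, which uses jet schemes. Our proof also counts jets, in the tradition of \cite{DL,EMY}. The finite-dimensional parameter space with a moving divisor is adapted from Drinfeld \cite{Dri}, and the use of Frobenius to make the genus of a curve negligible goes back to Mori \cite{Mor}. The use of adjunction and bend-and-break in Section \ref{sec:rays} follows \cite{Kaw,Kee}.

\medskip

The general termination conjecture is not settled here. All our termination results need a bigness hypothesis, and we do not prove the existence of contractions and flips assumed in Theorem \ref{thm:main} and Corollary \ref{cor:models}.

\section{Preliminaries}\label{sec:prelim}

Boundaries are effective $\R$-divisors and resolutions are projective. For singularities of pairs and for the Negativity lemma, which holds in any characteristic, see \cite{KM,Kol13}.

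A \emph{divisorial valuation} is a valuation $v=b\ord_E$, where $E$ is a prime divisor on a normal birational model and $b$ is a positive integer. Its \emph{log discrepancy} is $A_{X,\Delta}(v)=b\big(1+a(E,X,\Delta)\big)$, and we write $A_X=A_{X,0}$. The trivial valuation has log discrepancy $0$. If $G$ is $\R$-Cartier, then $v(G)$ is $b$ times the coefficient of $E$ in the pullback of $G$.

By Abhyankar's inequality and \cite[Lemma 2.45]{KM}, the restriction of a divisorial valuation to a subfield containing $k$ is trivial or divisorial. Likewise, a $\Z$-valued extension of a divisorial valuation to a finite field extension is divisorial.

\subsection{Steps of the MMP}\label{sec:steps}

\begin{dfn}\label{dfn:step}
Let $(Y,\Delta_Y)$ be a projective $\Q$-factorial klt pair. A \emph{step} of the $(K_Y+\Delta_Y)$-MMP is a diagram $Y\to Z\leftarrow Y^+$ of birational morphisms of normal projective varieties with the following properties. The morphism $Y\to Z$ is the non-trivial contraction of a $(K_Y+\Delta_Y)$-negative extremal ray, the variety $Y^+$ is $\Q$-factorial, and either $Y\to Z$ contracts a prime divisor and $Y^+=Z$, or the diagram is a flip.

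We say that \emph{contractions and flips exist in dimension $n$} if, for every such pair of dimension $n$, every $(K_Y+\Delta_Y)$-negative extremal ray of $\NEb(Y)$ defines either a step or a Mori fibre space.
\end{dfn}

\begin{lem}\label{lem:step}
Consider a step as above, and let $\beta$ be a rational class spanning its extremal ray. Let $\Gamma$ be the normalised graph of $Y\dashrightarrow Y^+$, with projections $\pi$ and $\pi^+$. Then there is a non-zero effective $\pi^+$-exceptional $\Q$-Cartier divisor $F$ on $\Gamma$ such that $-F$ is ample over $Z$ and
\begin{equation}\label{eq:step}
(\pi^+)^*G^+-\pi^*G=(G\cdot\beta)F
\end{equation}
for every $\R$-divisor $G$ on $Y$ with pushforward $G^+$. The support of $F$ contains every curve contracted over $Z$.
\end{lem}

\begin{proof}
Set $D=K_Y+\Delta_Y$, and define $F$ by \eqref{eq:step} for $G=D$. As $\Gamma$ is finite over $Y\times_ZY^+$, the divisor $-F$ is ample over $Z$. It is $\pi^+$-exceptional, so $F\geq0$ by the Negativity lemma. Given $G$, choose $c$ with $(G-cD)\cdot\beta=0$. Then $(\pi^+)^*(G^+-cD^+)-\pi^*(G-cD)$ is exceptional and numerically trivial over $Y^+$, hence zero. This gives \eqref{eq:step}, and taking $G$ to be an ample Cartier divisor shows that $F$ is $\Q$-Cartier. The last assertion holds since $F$ is negative on the curves in question.
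\end{proof}

Fix a projective $\Q$-factorial klt pair $(X,\Delta)$. A \emph{model} of $(X,\Delta)$ is a variety $Y$, together with its birational map from $X$, obtained by a finite sequence of steps. We write $G_Y$ for the pushforward of a divisor $G$ on $X$. By \eqref{eq:step}, pushforward defines a surjection $N^1(X)_\R\to N^1(Y)_\R$, so we regard $N_1(Y)_\R$ as a subspace of $N_1(X)_\R$.

For each model $Y$ and each divisorial valuation $v$, formula \eqref{eq:step} gives a rational class $m_Y(v)\in N_1(X)_\Q$ such that
\begin{equation}\label{eq:m}
v(G_Y)=v(G)+G\cdot m_Y(v)
\end{equation}
for all $\R$-divisors $G$ on $X$. For a step as in Lemma \ref{lem:step} we have
\begin{equation}\label{eq:move}
m_{Y^+}(v)=m_Y(v)+v(F)\beta.
\end{equation}
Moreover,
\begin{equation}\label{eq:A}
A_{Y,\Delta_Y}(v)=A_{X,\Delta}(v)-(K_X+\Delta)\cdot m_Y(v).
\end{equation}

The following convexity property of these classes is used repeatedly in Section \ref{sec:proofs}.

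\begin{lem}\label{lem:convex}
Let $Y$ and $Y'$ be models of $(X,\Delta)$.
\begin{enumerate}
\item[(i)] If $m_Y(v)=m_{Y'}(v)$ for all $v$, then $Y\dashrightarrow Y'$ is an isomorphism.
\item[(ii)] Let $Y\dashrightarrow Y^+$ be a step with ray $\R_+\beta$. Then for all $v$ and all $t>0$ we have
$$m_{Y'}(v)\neq m_Y(v)-t\beta\quad\text{and}\quad m_{Y'}(v)\neq m_{Y^+}(v)+t\beta.$$
\item[(iii)] Two consecutive steps have different rays.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the pullbacks of $G_Y$ and $G_{Y'}$ to the normalised graph agree for every $G$. Taking $G_Y$, and then $G_{Y'}$, to be ample, we see that the two projections contract the same curves. Hence both are isomorphisms.

For (ii), let $G\geq0$ be the strict transform on $X$ of an ample divisor on $Y$ which does not contain the centre of $v$. Then $v(G_Y)=0$ and $G\cdot\beta>0$. If the first inequality failed, then \eqref{eq:m} would give $v(G_{Y'})<0$, which is absurd. For the second it likewise suffices to find $G\geq0$ with $v(G_{Y^+})=0$ and $G\cdot\beta<0$. For a flip, take the strict transform of an ample divisor on $Y^+$ not containing the centre of $v$. For a divisorial contraction, take the strict transform of the contracted divisor.

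In both of the last two cases $G_{Y^+}$ is nef, which proves (iii).
\end{proof}

\subsection{Pairs with big boundary}\label{sec:big}

\begin{dfn}
A projective $\Q$-factorial pair $(X,\Delta)$ is \emph{admissible} if $\Delta$ is big and there are a resolution $\widetilde X\to X$ and $0<\varepsilon\leq1$ such that
\begin{equation}\label{eq:adm}
A_{X,\Delta}(v)\geq\varepsilon A_{\widetilde X}(v)\quad\text{for all divisorial valuations }v.
\end{equation}
\end{dfn}

We fix effective very ample divisors $H_1,\dots,H_\rho$ on $X$ which form a basis of $N^1(X)_\R$, and we set $H=\sum H_a$.

\begin{lem}\label{lem:alpha}
\begin{enumerate}
\item[(i)] A klt pair with a log resolution satisfies \eqref{eq:adm}. On a projective $\Q$-factorial variety, this condition persists, with a smaller $\varepsilon$, after a sufficiently small multiple of an effective divisor is added to the boundary.
\item[(ii)] A pair as in Theorem \ref{thm:rays} has the same MMPs as some admissible pair, whose log canonical class is a positive multiple of $K_X+\Delta$.
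\item[(iii)] If $(X,\Delta)$ is admissible, then there is $\alpha>0$ such that
\begin{equation}\label{eq:alpha}
\alpha\, v(G_Y)\leq A_Y(v)
\end{equation}
for all models $Y$, all divisorial valuations $v$ and all effective $\Q$-divisors $G\sim_\Q H$ on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
An snc pair with reduced boundary is log canonical. Hence \eqref{eq:adm} holds on a log resolution on which the crepant boundary has coefficients at most $1-\varepsilon$. On a smooth variety, an effective divisor with multiplicity at most $e$ at every point has log canonical threshold at least $1/e$, by Fedder's criterion and \cite[Theorem 3.3]{HW02}. Since multiplicities are bounded by degrees, we have $v(G)\leq CA_{\widetilde X}(v)$ for all effective $\R$-divisors $G$ in a fixed numerical class, with $C$ independent of $G$ and $v$. This proves (i).

For (ii), if $K_X+\Delta$ is big, add to $\Delta$ a small multiple of an effective divisor which is $\R$-linearly equivalent to $K_X+\Delta$.

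For (iii), write $\Delta\sim_\R cH+E$ with $c>0$ and $E\geq0$. By the estimate above, there is $0<s<1$ such that $\big(X,(1-s)\Delta+sE+scG\big)$ is klt for all $G$ as in the statement. Every $(K_X+\Delta)$-MMP is an MMP for this pair, hence $(Y,scG_Y)$ is klt. Take $\alpha=sc$.
\end{proof}

\subsection{On jets}

We need one inequality from the change of variables formula of \cite{DL}. We include a proof, since neither resolutions nor tameness are available to us.

\begin{lem}\label{lem:jets}
Let $W$ be a normal affine variety of dimension $d$, let $\Omega$ be a generator of $\omega_W$, and let $z\colon W\to\A^d$ be finite and generically \'etale. Set $J=dz_1\wedge\dots\wedge dz_d/\Omega$. Let $K/k$ be a field extension, and let $\gamma\colon\Spec K[[w]]\to W$ be an arc whose generic point is the generic point of $W$.

Assume that for all $N\gg0$ the coefficients of $z\circ\gamma$ modulo $w^N$ generate a field of transcendence degree at least $dN-\kappa$ over $k$. Then $v=\ord_\gamma$ is trivial or divisorial, and
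$$A_W(v)+v(J)\leq\kappa.$$
\end{lem}

\begin{proof}
Suppose that $z\circ\gamma$ lifts to a smooth variety $U$ with a generically \'etale morphism $h\colon U\to\A^d$. Let $e$ be the order of the Jacobian of $h$ along the lift, and let $b\geq0$ be the order along the lift of a smooth, possibly empty, divisor on $U$. We claim that
\begin{equation}\label{eq:be}
b+e\leq\kappa.
\end{equation}
For $N>2(b+e)$, the jets modulo $w^N$ on $U$ with these two orders form a set of dimension at most $dN-b$. In \'etale coordinates, adding $w^{N-e}\xi$ to such a jet does not change its image under $h$ whenever $\xi$ lies in the kernel of $dh$ modulo $w^e$. This kernel has dimension $e$. Hence the image has dimension at most $dN-b-e$, which proves \eqref{eq:be}.

Assume that $v$ is non-trivial. Starting with $U=\A^d$, as long as the centre of the lifted arc has codimension at least two, shrink $U$ so that the centre is smooth and blow it up. This increases $e$, so the process stops by \eqref{eq:be}. Thus $v|_{k(z)}$ is divisorial, and so $v=b\ord_E$ for a prime divisor $E$ on a normal birational model over $W$. Take for $U$ a smooth neighbourhood of the generic point of $E$ on which $E$ is smooth. Then $e=A_W(v)-b+v(J)$, and \eqref{eq:be} gives the result.
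\end{proof}

\section{On log canonical thresholds}\label{sec:lct}

This section is devoted to Theorem \ref{thm:lct}. We pass a family of curves through $x$, compose with Frobenius, and compare the dimensions of two fibres of a space of truncated maps. On the generic fibre the curves avoid $\Sing W$, which gives a lower bound. On the special fibre, Lemma \ref{lem:jets} gives an upper bound in terms of log discrepancies.

We use the following standard facts about a one-dimensional Cohen--Macaulay ring, see \cite[Appendix A.2--A.3]{Ful}. The cokernel of a square matrix whose determinant is a non-zero-divisor has the same length as the quotient by that determinant. On a reduced curve, the colength of a non-zero-divisor is the sum of its orders on the normalisation.

\begin{proof}[Proof of Theorem \ref{thm:lct}]
The proof has five steps.

\medskip

\emph{Step 1.} We choose coordinates. A general linear projection $z\colon W\to\A^d$ is finite, is \'etale at $x_\eta$, and satisfies $z(x_\eta)\notin z(\Sing W)$. Choose $y\in k[W]$ which generates $k(W)$ over $k(z)$. Let $g(z,y)$ be its monic minimal polynomial, set $Q=\partial g/\partial y$, and define $J$ as in Lemma \ref{lem:jets}. The trace duals of $k[W]$ and $k[z,y]$ over $k[z]$ are $J^{-1}k[W]$ and $Q^{-1}k[z,y]$, respectively. The first is contained in the second, hence
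\begin{equation}\label{eq:conductor}
Q\,k[W]\subseteq k[z,y]\quad\text{and}\quad Q\in J\,k[W].
\end{equation}

\medskip

\emph{Step 2.} In this step we construct the family of curves.

For general $c\in k^d$, consider the family of lines $\Spec O[t]\to\A^d$ given by $z(x)+tc$. Its generic member misses $z(\Sing W)$, which has codimension at least two. Its special member is not contained in the discriminant locus of $g$. The point $x$ defines a section of $W\times_{\A^d}\Spec O[t]$ over $\{t=0\}$. Let $S=\Spec B$ be the normalisation of the irreducible component containing this section, and let $\varphi\colon S\to W$ be the induced map.

The normal surface $S$ is Cohen--Macaulay, so $B$ is a finite projective, hence free, $O[t]$-module. The special fibre $S_0$ is generically \'etale over $\A^1$, and therefore reduced. Let $\delta$ be the colength of $k[S_0]$ in its normalisation.

Now let $q$ be a power of $p$. Replace $B$, $O$ and $t$ by $B^{1/q}$, $O^{1/q}$ and $t^{1/q}$, and compose $\varphi$ with $\Spec B^{1/q}\to\Spec B$. We regard $x$ and $\Phi$ as defined over the new ring $O$. Writing $\Nm$ for the norm from $B$ to $O[t]$, we have:
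\begin{enumerate}
\item[(a)] $B$ is finite and free over $O[t]$, and $S_0$ is a reduced curve whose invariant $\delta$ \emph{does not depend on $q$};
\item[(b)] $\varphi$ maps the generic fibre $S_\eta$ into $W^\sm$, and the reduction of $\Nm(\varphi^*Q)$ in $k[t]$ is non-zero;
\item[(c)] $S_\eta$ has a rational point $\sigma$ over $t=0$ at which $t$ is an \'etale coordinate, and near $\sigma$ the map $\varphi$ is congruent modulo $t^q$ to the constant map $x_\eta$.
\end{enumerate}

By (b) and Hensel's lemma, $\Nm(\varphi^*Q)$ is the product of a monic polynomial $P_\varphi\in O[t]$ and a polynomial whose reduction is a non-zero constant. Set $\nu=\deg P_\varphi$, and fix integers
$$a>\nu\quad\text{and}\quad M\geq aq\mu+2.$$

\medskip

\emph{Step 3.} In this step we define the parameter space and bound its dimension from below.

Let $P_1$ be a monic polynomial of degree $\nu$ over an $O$-algebra $O'$. Set $P=tP_1$ and $B_P=(B\otimes_OO')/(P^M)$. This is a free $O'$-module, whose rank we denote by $\ell$. Let $\mathcal N$ be the scheme of finite type over $O$ which parametrises triples $(P_1,z,y)$ with $z\in B_P^d$ and $y\in B_P$ such that
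\begin{equation}\label{eq:N}
g(z,y)=0\quad\text{and}\quad\Nm Q(z,y)=P_1\cdot(\text{unit})\ \text{ in }O'[t]/(P^M).
\end{equation}
The second condition consists of $\nu$ equations and an open condition. The pair $(P_\varphi,\varphi)$ gives an $O$-point of $\mathcal N$.

At a point of $\mathcal N$ with values in a field $O'$, let $\widehat B$ be the $P$-adic completion of $B\otimes_OO'$. Every lift of $Q(z,y)$ to $\widehat B$ has norm $P_1$ up to a unit. Hence it divides $P$ and has colength $\nu$, and the annihilator of $Q(z,y)$ in $B_P$ has dimension $\nu$. This annihilator is the tangent space to the fibre of the projection
$$\mathrm{pr}\colon(P_1,z,y)\longmapsto(P_1,z).$$
Thus the fibres of $\mathrm{pr}$ have dimension at most $\nu$.

Let $Q^*\in B_P$ be the adjugate of $Q=Q(z,y)$, so that $QQ^*=\Nm Q$. The annihilator of $Q$ is generated by $\zeta=tP^{M-1}Q^*$. Since $\zeta^2=0$ and $M\geq3$, the substitution
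\begin{equation}\label{eq:tail}
(P_1,z,y)\longmapsto(P_1,z,y+\zeta\xi),\qquad\xi\in B_P,
\end{equation}
preserves $\mathcal N$.

Over the fraction field of $O$, the pairs $(P_1,\psi)$ with $\psi\colon\Spec B_P\to W^\sm$ form a smooth scheme of dimension $\nu+d\ell$, since $W^\sm$ is smooth. Impose on them the second condition in \eqref{eq:N}, as well as the $dq$ equations which say that $\psi\equiv x_\eta$ modulo $t^q$ at $\sigma$. By (b) and (c), the pair $(P_\varphi,\varphi)$ satisfies these conditions. Let $\mathcal T$ be an irreducible component, through this point, of the resulting scheme. Then
$$\dim\mathcal T\geq d\ell-dq.$$

Let $j=\dim B_P/(\psi^*J)$, where $\psi$ is the generic point of $\mathcal T$. By \eqref{eq:conductor}, every lift of $\psi^*J$ to $\widehat B$ divides $P$, and so has colength $j$. The tangent space at $\psi$ to the fibre of $(P_1,\psi)\mapsto(P_1,z\circ\psi)$ lies in the kernel of $dz\colon\psi^*T_W\to B_P^d$. This kernel has the same dimension as the cokernel. That dimension is at most $j$, as one sees by lifting the matrix of $dz$ to $\widehat B$. Hence the image of $\mathcal T$ in the space of pairs $(P_1,z)$ has dimension at least $d\ell-dq-j$.

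Map $\mathcal T$ to $\mathcal N$, apply all substitutions \eqref{eq:tail}, and let $\mathcal N^\circ\subseteq\mathcal N$ be the closure of the resulting irreducible set. It is integral and flat over $O$, and it contains the $O$-point $(P_\varphi,\varphi)$. Therefore its special fibre is non-empty, and every component of the special fibre has the dimension of the generic fibre, which is at least
\begin{equation}\label{eq:lower}
d\ell-dq-j+\nu.
\end{equation}

By \eqref{eq:conductor} we may write $QJ^a$ and $Q\Phi^a$ as polynomials in $z$ and $y$, and evaluate them on $\mathcal N$. At every point of $\mathcal N^\circ$ we have
\begin{equation}\label{eq:lengths}
\dim B_P/(QJ^a,P^{M-1})\geq aj\quad\text{and}\quad\dim B_P/(Q\Phi^a,t^{M-1})\geq aq\mu.
\end{equation}
Indeed, both dimensions are upper semicontinuous and are unchanged by \eqref{eq:tail}, so it suffices to check the inequalities at the generic point $\psi$ of $\mathcal T$. The first holds because the $a$-th power of a lift of $\psi^*J$ has colength $aj$ and divides $P^{M-1}$. The second holds because $\psi^*\Phi$ vanishes to order at least $q\mu$ at $\sigma$.

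\medskip

\emph{Step 4.} In this step we extract valuations from the special fibre.

Fix a component of the special fibre of $\mathcal N^\circ$, and let $s$ be the number of distinct non-zero roots of $P_1$ at its general point. The polynomials $P_1$ which occur on this component vary in a family of dimension at most $s$. Fix a general one, $P_1\in k[t]$. By \eqref{eq:lower} and the bound on the fibres of $\mathrm{pr}$, there is an irreducible subvariety $\mathcal V$ of the special fibre of $\mathcal N^\circ$, lying over $P_1$, whose image under $z$ has codimension at most
\begin{equation}\label{eq:codim}
dq+j+s
\end{equation}
in $B_P^d$.

Let $(z,y)$ be the generic point of $\mathcal V$. Lift $z$ to $\widehat B^d$ and add $P^M\tau$, where the coordinates of $\tau$ in a topological $k$-basis of $\widehat B^d$ are new indeterminates. Call the result $\tilde z$, and let $K$ be the field generated by these indeterminates over $k(\mathcal V)$. Since $Q$ divides $P$ and $M\geq3$, Hensel's lemma gives $\tilde y\equiv y$ modulo $P^{M-1}$ with $g(\tilde z,\tilde y)=0$.

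Let $I$ be the set of points of the normalisation of $S_0$ over $\{P=0\}$, and let $I_0\subseteq I$ consist of those over $\{t=0\}$. At each $i\in I$, the solution $(\tilde z,\tilde y)$ defines an arc over $K$ on the hypersurface $\{g=0\}$. As $\tau$ is generic, no non-zero polynomial in $z$ vanishes on this arc. Hence it lifts to an arc $\gamma_i$ on the normalisation $W$ of the hypersurface, and $v_i=\ord_{\gamma_i}$ is a valuation of $k(W)$.

We have $\sum_{i\in I}v_i(Q)=\nu$. Therefore \eqref{eq:lengths} gives
$$\nu+a\sum_{i\in I}v_i(J)\geq aj\quad\text{and}\quad\nu+a\sum_{i\in I_0}v_i(\Phi_0)\geq aq\mu.$$
Since $a>\nu$ and the sums are integers, we conclude that
\begin{equation}\label{eq:orders}
\sum_{i\in I}v_i(J)\geq j\quad\text{and}\quad\sum_{i\in I_0}v_i(\Phi_0)\geq q\mu.
\end{equation}

\medskip

\emph{Step 5.} For a finite list of elements of $K$, call its length minus its transcendence degree over $k$ its \emph{defect}. For every $N\geq M$, the coordinates of $\tilde z$ modulo $P^N$ have defect at most \eqref{eq:codim}. The map from $k[S_0]/(P^N)$ to the corresponding quotient of the normalisation is a linear map between spaces of equal dimension, whose cokernel has dimension at most $\delta$. Passing to the normalisation therefore increases the defect by at most $d\delta$.

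The sum of the defects of the individual branches is at most their joint defect, and the defect of each branch is non-decreasing in the order of truncation. Thus Lemma \ref{lem:jets} applies to every $\gamma_i$, and it gives
$$\sum_{i\in I}\big(A_W(v_i)+v_i(J)\big)\leq dq+j+s+d\delta.$$
Over each of the $s$ non-zero roots of $P_1$ there is a point $i$ with $v_i(Q)>0$. This valuation is non-trivial, so $A_W(v_i)\geq1$ as $W$ is canonical. Together with the first inequality in \eqref{eq:orders}, this yields
$$\sum_{i\in I_0}A_W(v_i)\leq d(q+\delta).$$
By the second inequality in \eqref{eq:orders} we obtain $\lct(W;\Phi_0)\leq d(q+\delta)/q\mu$. It remains to let $q\to\infty$.
\end{proof}

\section{On extremal rays}\label{sec:rays}

Throughout this section, $(X,\Delta)$ is an admissible pair of dimension $n$, and $\varepsilon$, $H_a$, $H$ and $\alpha$ are as in \S\ref{sec:big}. We bound first the denominators and then the sizes of the classes of extremal curves.

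Let $Y$ be a model, and let $\gamma\colon\Spec k[[t]]\to Y$ be an arc whose generic point lies in $Y^\sm$. Every integral divisor $D$ on $Y$ is linearly equivalent to one whose support does not contain that point. Hence $\ord_\gamma D$ is well defined in $\Q/\Z$.

\begin{thm}\label{thm:denominators}
For every $Y$ and $\gamma$ as above and every $a$, the order of $\ord_\gamma H_{a,Y}$ in $\Q/\Z$ is at most
$$\frac{(n+2)^n}{\alpha^n\,(H^n)}.$$
\end{thm}

\begin{proof}
Let $r$ be this order. Choose a positive integer $c$ and a divisor $D\sim cH_{a,Y}$, not containing the generic point of $\gamma$, such that $\ord_\gamma D+1/r\in\Z$. Choose $K_Y$ not containing that point either. Let $\Spec R$ be an affine neighbourhood of the centre of $\gamma$ on which $ND$, $NK_Y$ and $NH_Y$ are principal for some positive integer $N$. Then $b=N/r$ is an integer.

\medskip

\emph{Step 1.} We introduce two torus covers:
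$$W_1=\Spec\bigoplus_{i\in\Z}R(iD)s_1^i\quad\text{and}\quad W=\Spec\bigoplus_{(i,j)\in\Z^2}R(iD+jK_Y)s_1^is_2^j.$$
These are normal varieties of dimensions $n+1$ and $n+2$. They are torus bundles over the smooth locus of $\Spec R$, and the complements of these bundles have codimension at least two. If $\omega$ is a rational form with divisor $K_Y$, then
$$\Omega=s_2^{-1}\,\omega\wedge\frac{ds_1}{s_1}\wedge\frac{ds_2}{s_2}$$
generates $\omega_W$.

Let $w$ be a divisorial valuation centred on $W$, with restriction $v$ to $k(Y)$. We claim that
\begin{equation}\label{eq:cover}
A_W(w)\geq A_Y(v)\quad\text{and}\quad A_W(w)>0.
\end{equation}
If $v$ is trivial, then $w$ is centred in the smooth locus and this is clear. Otherwise, let $v$ be a multiple of $\ord_E$, and let $U$ be a neighbourhood of the generic point of $E$ on which $(U,E)$ is snc. Up to a unit on $W$, the form $\Omega^{\otimes N}$ is the product of a generator of $\OO_Y(NK_Y)$ and $(ds_1/s_1\wedge ds_2/s_2)^{\otimes N}$. Hence $A_W(w)-A_Y(v)$ is the log discrepancy of $w$ with respect to $U\times(\mathbb P^1)^2$, with boundary the sum of $E$ and the toric boundary. This pair is log canonical, and \eqref{eq:cover} follows. In particular, $W$ is canonical.

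Let $m$ be a large multiple of $N$. For $0\leq i<N$, set $V_i=H^0(X,mH+icH_a)$. Trivialising $mH_Y$, we view $V_i$ as a space of functions of degree $i$ on $W_1$. The divisor on $X$ of a non-zero $f\in V_i$ is dominated by a member of $|(m+Nc)H|$. Therefore \eqref{eq:alpha} and \eqref{eq:cover} give
\begin{equation}\label{eq:lctlower}
\lct(W;f)\geq\frac{\alpha}{m+Nc}\quad\text{for all }0\neq f\in V_i.
\end{equation}

\medskip

\emph{Step 2.} In this step we construct a function of high multiplicity.

Lift $\gamma$ to a point $\Sigma\in W_1\big(k((t))\big)$ by setting $s_1=t^{\ord_\gamma D+1/r}$. Let $u\in k[W_1]$ be a homogeneous unit of degree $N$. Then $u(\Sigma)$ has order $b$, so $k((t))$ has degree $b$ over $k((u))$.

The point $\Sigma$ defines a maximal ideal $\mathfrak p$ of the $n$-dimensional ring
$$k[W_1]\otimes_{k[u]}k((u)),$$
with residue degree at most $b$ over $k((u))$. This ring is regular at $\mathfrak p$, because $W_1$ is smooth at $\Sigma$ and $k((u))$ is separable over $k(u)$. Hence its quotient by $\mathfrak p^\mu$ has dimension at most $b\binom{\mu+n-1}{n}$ over $k((u))$.

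Let $\mu$ be the largest integer such that
$$b\binom{\mu+n-1}{n}<\sum_{i=0}^{N-1}\dim V_i.$$
The right-hand side is asymptotic to $N(H^n)m^n/n!$, so
\begin{equation}\label{eq:mu}
\lim_{m\to\infty}\mu/m=\big(r\,(H^n)\big)^{1/n}.
\end{equation}
By the choice of $\mu$, some non-zero element $\Psi$ of $\bigoplus_iV_i\otimes_kk[[u]]$ lies in $\mathfrak p^\mu$. Write
$$\Psi=\sum_{e\geq0}\sum_{i=0}^{N-1}u^ef_{e,i},\qquad f_{e,i}\in V_i.$$
The terms of this sum have pairwise different degrees $eN+i$.

\medskip

\emph{Step 3.} We now degenerate $\Psi$ to its lowest term.

Set $t=\lambda^N$ and $O=k[[\lambda]]$. Lift $\gamma$ to a point $x$ of $W$ by setting $s_1=\lambda^{N\ord_\gamma D}$ and $s_2=\lambda^{N\ord_\gamma K_Y}$. Homogeneous units have order zero at $x$. The $N$-th power of a homogeneous function is the product of such a unit and an element of $R$. Hence $x\in W(O)$, and $x_\eta$ lies in the smooth locus. For homogeneous $h\in k[W_1]$ we have $h(\Sigma)=\lambda^{b\deg h}h(x)$.

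Let $[u^e]\in O[u]$ be the remainder of $u^e$ on division by $(u-u(x))^\mu$, and set
$$\Psi'=\sum_{e,i}\lambda^{b(eN+i)}[u^e]f_{e,i}.$$
This sum converges in a finite $O$-submodule of $k[W]\otimes O$.

Let $\mathfrak m$ be the ideal of $x_\eta$ in $k[W]\otimes k((\lambda))$. The rule $h\mapsto\lambda^{b\deg h}h$, applied termwise to power series in $u$, defines a ring homomorphism
$$k[W_1]\otimes_{k[u]}k((u))\longrightarrow\big(k[W]\otimes k((\lambda))\big)/\mathfrak m^\mu.$$
Its composite with evaluation at $x_\eta$ is evaluation at $\Sigma$, so it kills $\mathfrak p^\mu$. It sends $\Psi$ to the class of $\Psi'$. Hence $\Psi'$ has multiplicity at least $\mu$ at $x_\eta$.

Let $u^ef$ be the non-zero term of $\Psi$ of least degree, and let $\Phi$ be $\Psi'$ divided by the corresponding power of $\lambda$. Then $\Phi_0$ is the product of $f$ and a function which does not vanish at the closed point of $x$. After inverting that function, Theorem \ref{thm:lct} and \eqref{eq:lctlower} give
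$$\frac{\alpha}{m+Nc}\leq\frac{n+2}{\mu}.$$
The theorem follows from \eqref{eq:mu}.
\end{proof}

From now on, $r$ denotes a positive integer which annihilates all the classes $\ord_\gamma H_{a,Y}$ in Theorem \ref{thm:denominators}. Define the lattice
$$\Lambda=\{\xi\in N_1(X)_\R\mid H_a\cdot\xi\in\Z\text{ for all }a\}.$$

\begin{lem}\label{lem:integral}
Let $Y$ be a model.
\begin{enumerate}
\item[(i)] For every divisorial valuation $v$ we have $m_Y(v)\in\frac1r\Lambda$.
\item[(ii)] Let $\pi\colon\Gamma\to Y$ be a projective birational morphism from a normal variety, and let $C\subseteq\Gamma$ be a curve meeting $\Gamma^\sm$. Then $\pi^*H_{a,Y}\cdot C\in\frac1r\Z$ for all $a$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply Theorem \ref{thm:denominators} to a general arc transversal to the divisor defining $v$.

For (ii), the divisor $r\pi^*H_{a,Y}$ is integral by (i), hence Cartier at the generic point of $C$. Replace it by a linearly equivalent divisor $G$ whose support does not contain $C$. Then $G\cdot C$ is the sum of the orders of $G$ along the arcs given by the branches of $C$. Each such arc has its generic point in $\Gamma^\sm\setminus\Supp G$. By the implicit function theorem over $k((t))$, it can be approximated $t$-adically, without changing its order along $G$, by an arc whose generic point lies in the open set which $\pi$ maps isomorphically into $Y^\sm$. That order is an integer by the choice of $r$.
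\end{proof}

\begin{thm}\label{thm:finite}
The ray of every step $Y\dashrightarrow Y^+$ between models of $(X,\Delta)$ is spanned by a class $\xi\in\frac1r\Lambda$ such that
$$|H_a\cdot\xi|\leq\frac{2n^2}{\alpha\varepsilon}\quad\text{for all }a.$$
In particular, only finitely many rays occur.
\end{thm}

\begin{proof}
We use the notation of Lemma \ref{lem:step}. Assume first that the step is divisorial, or that it is a flip with $K_Y\cdot\beta\leq0$. Then for each component $E$ of $F$ we have
\begin{equation}\label{eq:compare}
A_{Y^+}(E)\geq\varepsilon A_Y(E).
\end{equation}
For a flip this follows from \eqref{eq:step} applied to $K_Y$. For a divisorial contraction we have $A_Y(E)=1$ and $A_{Y^+}(E)\geq A_{X,\Delta}(E)\geq\varepsilon$.

Choose a component $E$ of $F$ for which $\theta=A_{Y^+}(E)/\ord_E(F)$ is \emph{maximal}. By \eqref{eq:step}, \eqref{eq:alpha} and \eqref{eq:compare},
$$|H_a\cdot\beta|\ord_E(F)=\big|\ord_E(H_{a,Y^+})-\ord_E(H_{a,Y})\big|\leq\frac{A_{Y^+}(E)}{\alpha\varepsilon},$$
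that is,
\begin{equation}\label{eq:theta}
|H_a\cdot\beta|\leq\frac{\theta}{\alpha\varepsilon}.
\end{equation}
The components of $F$ are exactly the $\pi^+$-exceptional divisors. By the maximality of $\theta$ we can write
$$(\pi^+)^*K_{Y^+}+\theta F=K_\Gamma+E+\Theta,$$
where $\Theta\geq0$ does not contain $E$. Let $T$ be the normalisation of $E$. The different is effective \cite[Proposition 4.5]{Kol13}, so
\begin{equation}\label{eq:adjunction}
K_T+\Theta_T\sim_\Q\big((\pi^+)^*K_{Y^+}+\theta F\big)|_T\quad\text{with }\Theta_T\geq0.
\end{equation}

Set $e=\dim T=n-1$ and $b=\dim\pi^+(E)<e$. Let $P$ be the pullback to $T$ of an ample Cartier divisor on $Y^+$, and set $L=-F|_T$. For $N\gg0$ the divisor $L_N=L+NP$ is ample, and $c=P^b\cdot L^{e-b}$ is positive. By \eqref{eq:adjunction}, as $N\to\infty$ we have
$$L_N^e=\tbinom{e}{b}cN^b+o(N^b)\quad\text{and}\quad-K_T\cdot L_N^{e-1}\geq\theta\tbinom{e-1}{b}cN^b+o(N^b).$$

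We apply the theorem of Miyaoka and Mori in the form of \cite[Theorem II.5.8]{Kol96}, which is valid in any characteristic. It states that if a projective variety $T$ is smooth along a curve $C'$ with $K_T\cdot C'<0$, and if $L'$ is nef, then through each point of $C'$ there passes a rational curve $C$ with
$$L'\cdot C\leq2\dim T\,\frac{L'\cdot C'}{-K_T\cdot C'}.$$
Take $L'=L_N$, and let $C'$ be a general complete intersection curve for a multiple of $L_N$. For $N\gg0$ we obtain a curve $C$, whose image meets $\Gamma^\sm$, with
$$L_N\cdot C\leq\frac{2e^2}{(e-b)\theta}+o(1)\leq\frac{2n^2}{\theta}.$$
If $L_{N_0}$ is ample, then $L_N\cdot C\geq(N-N_0)P\cdot C$. So for large $N$ the curve $C$ is contracted over $Y^+$. Denoting its image in $\Gamma$ again by $C$, we have $0<-F\cdot C\leq2n^2/\theta$.

Set $\xi=(-F\cdot C)\beta$. By \eqref{eq:step} we have $H_a\cdot\xi=\pi^*H_{a,Y}\cdot C$, so $\xi\in\frac1r\Lambda$ by Lemma \ref{lem:integral}(ii). The required bound follows from \eqref{eq:theta}.

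Finally, if the step is a flip with $K_Y\cdot\beta>0$, then $A_Y\geq A_{Y^+}$, and the components of $F$ are exactly the $\pi$-exceptional divisors. The same argument applies with $Y$ and $Y^+$ interchanged. Now $C$ is contracted over $Y$, and $H_a\cdot\xi=-(\pi^+)^*H_{a,Y^+}\cdot C$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

By Lemma \ref{lem:alpha}(ii), in all the proofs below we may assume that $(X,\Delta)$ is admissible. Set $D=K_X+\Delta$. Let $\mathcal C\subseteq\Lambda$ be the set of primitive generators of the rays of all steps between models of $(X,\Delta)$. The \emph{class} of a step is the element of $\mathcal C$ which spans its ray.

\begin{proof}[Proof of Theorem \ref{thm:rays}]
The set $\mathcal C$ is finite by Theorem \ref{thm:finite}, which is (i).

For (ii), call $L$ \emph{general} if the numbers $(L\cdot\beta)/(D\cdot\beta)$, for $\beta\in\mathcal C$, are pairwise distinct. This excludes finitely many hyperplanes. In an MMP with scaling of $L$, the classes $\beta_i$ of the steps satisfy $(D+\lambda_iL)\cdot\beta_i=0$ for some $\lambda_0\geq\lambda_1\geq\dots>0$. If $L$ is general, then $\lambda_i$ and $\beta_i$ determine each other. By Lemma \ref{lem:convex}(iii), the sequence $\lambda_i$ is strictly decreasing. Hence there are at most $|\mathcal C|$ steps.
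\end{proof}

Corollary \ref{cor:models} is the case $Y=X$ of the next lemma.

\begin{lem}\label{lem:run}
Assume the existence of contractions and flips in dimension $n$. Then from every model $Y$ of $(X,\Delta)$ one reaches a minimal model or a Mori fibre space in at most $|\mathcal C|$ steps.
\end{lem}

\begin{proof}
Choose a general $L$ such that $L_Y$ is ample. By the previous proof, it suffices to show that an MMP of $Y$ with scaling of $L$ can always be continued until it reaches one of these two outcomes.

Let $Y'$ be a model on which $D$ is not nef, and let $\lambda>0$ be the smallest number such that $D+\lambda L$ is nef on $Y'$. If some $D$-negative extremal ray of $Y'$ defines a Mori fibre space, then we stop. Otherwise all these rays define steps, so there are finitely many of them. For $0\leq t<\lambda$, the divisor $D+tL$ is negative on some extremal ray, which is necessarily $D$-negative. Letting $t\to\lambda$, we find a $D$-negative extremal ray on which $D+\lambda L$ vanishes. After the corresponding step, $D+\lambda L$ is still nef by \eqref{eq:step}.
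\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $\Delta'=\Delta+\sum\eta_aH_a$ for small positive real numbers $\eta_a$. The pair $(X,\Delta')$ is admissible by Lemma \ref{lem:alpha}(i), and $K_X+\Delta'$ is big. Since $\mathcal C$ is finite, we may assume that $K_X+\Delta'$ is negative on $\mathcal C$. Then every $(K_X+\Delta)$-MMP is a $(K_X+\Delta')$-MMP. Choosing the $\eta_a$ very general and replacing $\Delta$ by $\Delta'$, and $\mathcal C$ accordingly, we may assume that $D$ is big and that its coordinates in the basis $H_1,\dots,H_\rho$ are linearly independent over $\Q$.

We claim that $D$ is nef on at most one model. If it is nef on $Y$ and on $Y'$, then by the Negativity lemma the pullbacks of $D_Y$ and $D_{Y'}$ to a common normal model agree. Thus $D\cdot m_Y(v)=D\cdot m_{Y'}(v)$ for all $v$. These two classes are rational, so they are equal by the choice of $D$. The claim follows from Lemma \ref{lem:convex}(i).

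Next, a step is determined by its target and its class. Indeed, let $Y_1\dashrightarrow Y^+$ and $Y_2\dashrightarrow Y^+$ be steps of class $\beta$. By \eqref{eq:move}, the difference $m_{Y_1}(v)-m_{Y_2}(v)$ is a multiple of $\beta$ for each $v$. By Lemma \ref{lem:convex}(ii), applied to both steps, this multiple is zero. Hence $Y_1=Y_2$.

Since $D$ is big, Lemma \ref{lem:run} shows that each model is joined to the unique minimal model by at most $|\mathcal C|$ steps. By the previous paragraph, it is determined by the sequence of the classes of these steps. Hence there are finitely many models. No model occurs twice in one MMP, since by \eqref{eq:move} and \eqref{eq:A} each step increases some log discrepancy and decreases none. Therefore every MMP terminates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Fix an MMP $X=Y_0\dashrightarrow Y_1\dashrightarrow\cdots$. Let $\beta_i$ be the class of the step $Y_i\dashrightarrow Y_{i+1}$, and write $m_i=m_{Y_i}$. Say that a divisorial valuation $v$ \emph{moves at time $i$} if $m_{i+1}(v)\neq m_i(v)$. By Lemma \ref{lem:step}, this happens whenever its centre lies in the exceptional locus of the step.

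Set $\eta=\min\{-D\cdot\beta\mid\beta\in\mathcal C\}>0$. If $v$ moves at time $i$, then $m_{i+1}(v)-m_i(v)=t\beta_i$ with $t\geq1/r$, by \eqref{eq:move} and Lemma \ref{lem:integral}(i). By \eqref{eq:A}, each move increases the log discrepancy of $v$ by at least $\eta/r$.

The classes of the successive moves of $v$ form a word in the alphabet $\mathcal C$. We claim that if the words of $v$ and $w$ begin with the same $l$ letters, then the first $l$ moves of $v$ and $w$ occur at the same times. By induction we may assume this for the first $l-1$ moves. Suppose that the $l$-th move of $v$ occurs at time $i$ and that of $w$ at time $j>i$. Then $\beta_i=\beta_j$, and $w$ does not move at the times $i,\dots,j-1$. Hence
$$m_{j+1}(w)=m_{i+1}(w)+t\beta_i\quad\text{for some }t>0.$$
This contradicts Lemma \ref{lem:convex}(ii) for the step $Y_i\dashrightarrow Y_{i+1}$, and the claim is proved.

Now for each time $i$ as in the statement of the theorem, choose $v$ which moves at time $i$ and satisfies $A_{Y_i,\Delta_{Y_i}}(v)\leq b$. Attach to $i$ the word of $v$ up to and including this move. This word has at most $1+br/\eta$ letters, and by the claim it determines $i$. We may thus take $N$ to be the number of words of at most this length.
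\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
An MMP has only finitely many divisorial steps. Consider a flip $Y\dashrightarrow Y^+$ whose flipping or flipped locus has a component of codimension two. The local ring at the generic point of this component is an excellent normal ring of dimension two. There is a divisor centred at this point with log discrepancy at most $2$: blow up the point if the ring is regular, and otherwise take an exceptional divisor of the minimal resolution \cite[Theorem 2.25]{Kol13}. Its log discrepancy with respect to $(Y,\Delta_Y)$ is then at most $2$, and its centre on $Y$ lies in the flipping locus. By Theorem \ref{thm:low} there are only finitely many such flips.

Finally, for any flip, a component of the divisor $F$ from Lemma \ref{lem:step} maps finitely to the product of the flipping and flipped loci. Hence their dimensions add up to at least $n-1$, as in \cite[Lemma 5-1-17]{KMM}. If $n=4$, then one of them has codimension two, so the MMP terminates.
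\end{proof}

\end{document}
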